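\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\om}{\omega}
\newcommand{\sse}{\subseteq}
\newcommand{\rest}{\upharpoonright}
\newcommand{\cp}{\mathcal P}
\newcommand{\cs}{\mathcal S}
\newcommand{\cm}{\mathcal M}
\newcommand{\cy}{\mathcal Y}
\newcommand{\fh}{\mathfrak H}
\newcommand{\bq}{\mathbf Q}
\newcommand{\hull}[1]{\langle #1\rangle}
\newcommand{\sk}{\operatorname{Sk}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\otp}{\operatorname{otp}}

\title[Forcing with chains of submodels of three sizes]{Forcing with chains of elementary submodels of three sizes}
\author{Claude}
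\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct in ZFC a forcing notion $\cp$ of cardinality $\aleph_4$, built from finite chains of models, which is strongly proper for stationarily many models of each of the sizes $\aleph_0$, $\aleph_1$ and $\aleph_2$. Forcing with $\cp$ collapses $\aleph_4$ and preserves every other cardinal. More generally, each interval $(\aleph_3,\aleph_m]$ with $m<\om$ can be collapsed by itself over any ground model.
\end{abstract}

\maketitle

\section{Introduction}

Todorcevic \cite[Theorem 6]{pfa} showed that finite $\in$-chains of countable elementary submodels can be used to collapse the cardinals in $(\aleph_1,\aleph_m]$ and no others, whatever the size of the continuum. In their study of the matrix version of this poset, Kuzeljevic and Todorcevic \cite{kt} ask for its analogues at higher cardinals. The test problem goes back to Abraham \cite{abraham}: given a regular $\kappa$, does ZFC prove that some forcing collapses $\kappa^+$ and nothing else? The L\'evy collapse does this only when $2^{<\kappa}\le\kappa^+$. Abraham solved the problem for $\aleph_2$ and asked about $\aleph_3$. That case was settled by Asper\'o \cite{aspero}, whose work left $\aleph_4$ open. We prove the following.

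\begin{theorem}\label{main}
Let $\lambda\ge\aleph_4$ be a cardinal such that $\lambda<\aleph_\om$ or $\lambda^{\aleph_2}=\lambda$. There is a forcing notion $\cp$ of cardinality $\lambda$ which is strongly proper for stationarily many models of each of the sizes $\aleph_0,\aleph_1,\aleph_2$ and which collapses exactly the cardinals in $(\aleph_3,\lambda]$. In particular, ZFC proves that there is a forcing notion collapsing $\aleph_4$ and preserving all other cardinals.
\end{theorem}

Finite side conditions preserving two cardinals were found by Friedman \cite{friedman} and Mitchell \cite{mitchell} and were simplified by Neeman \cite{neeman}; see \cite{gallart,jk} for recent developments. The closest precursor of our poset is the one with models of three sizes announced by Neeman \cite{neemanslides}. The idea of putting non-elementary countable ``towers'' among the models is his, and the objects we call clocks are his side conditions of two types.

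The difficulty in Theorem \ref{main} is the size of the poset. Suppose that $M\in N\in K$ are models of sizes $\aleph_2,\aleph_1,\aleph_0$ and that $M\notin K$. A condition has to keep room inside $M$ for all the sets $N'\cap M$ with $N\sse N'\in K$ and $|N'|=\aleph_1$, so this countable family should be an element of $M$. But we may use only $\lambda$ countable sets in all, while $2^{\aleph_0}$ can be much larger. Nor can we expect models to be approachable with respect to a small family fixed in advance, in view of Mitchell's theorem on $I[\om_2]$ \cite{mitchell}. Our main observation, Lemma \ref{hidden}, is that in this configuration the required family belongs to $M$ anyway. Its proof has the flavor of Shelah's club guessing \cite{shelah}. The second ingredient is the ordering. Our chains need not be closed under intersections. Instead, a clock prescribes which intersections must accompany the models added later.

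\section{Preliminaries}

Let $\lambda$ be as in Theorem \ref{main}. Fix a large regular $\theta$ and a well-ordering $<_\theta$ of $H_\theta$, and let $\fh=(H_\theta,\in,<_\theta,\lambda)$. For $X\in H_\theta$ let $\pi_X:|X|\to X$ be the $<_\theta$-least bijection. Choose $W_i\prec\fh$ for $i<\om_1$ so that $|W_i|=\lambda\sse W_i$ and $(W_j:j<i)\in W_i$. Put $W=\bigcup_{i<\om_1}W_i$, $e=\pi_W$ and $e_i=\pi_{W_i}$. Let $\fh^+$ be $\fh$ with a constant for $(W_i:i<\om_1)$, and let $\sk$ denote the Skolem hull in $\fh^+$. For $A\prec\fh^+$ we have
\begin{equation}\label{code}\textstyle
A\cap W=e[A\cap\lambda]=\bigcup_{i\in A\cap\om_1}e_i[A\cap\lambda].
\end{equation}
A set $X\sse\lambda$ is \emph{elementary} if $\sk(X)\cap\lambda=X$. For $Y\sse H_\theta$, a set $t\sse\om_2$ is \emph{$Y$-closed} if $\sk(t\cup Y)\cap\om_2=t$. Both properties are preserved by intersections. Clubs are subsets of $\om_2$ unless the context says otherwise.

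\begin{lemma}\label{closed}
Let $Y\sse H_\theta$.
\begin{enumerate}
\item If $Y\sse A\prec\fh^+$, then $A\cap\sk(\om_2\cup Y)=\sk((A\cap\om_2)\cup Y)$.
\item An ordinal below $\om_2$ is $Y$-closed iff it lies in every club from $\sk(Y)$. The supremum of a $Y$-closed set is $Y$-closed.
\item Let $y$ be $Y$-closed and $\xi<\sup y$. Suppose that $\xi$ is $Y$-closed, or that $\xi$ belongs to a $Y$-closed $y'$ with $y\cap y'\sse\xi$. Then $\min(y\setminus\xi)$ is $Y$-closed.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (2) are standard. For (3), suppose that $\xi^*=\min(y\setminus\xi)$ is not in a club $D\in\sk(Y)$. Then $\sup(D\cap\xi^*)\in y\cap\xi^*\sse\xi$, so $D\cap[\xi,\xi^*]=\emptyset$. This is impossible if $\xi$ is $Y$-closed. In the other case it gives $\min(D\setminus\xi)=\min(D\setminus\xi^*)\in y'\cap y$, again a contradiction.
\end{proof}

For $k\in\{1,2\}$, a submodel $A\prec\fh^+$ of size $\aleph_k$ is \emph{approachable} (cf.\ \cite{fms}) if it is the union of a continuous chain $(A^\zeta:\zeta<\om_k)$ of elementary submodels of size $\aleph_{k-1}$ with $(A^\eta:\eta\le\zeta)\in A^{\zeta+1}$. The next fact is well known.

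\begin{lemma}\label{trace}
If $A$ is approachable, then $A\cap\lambda\in W_0$. Consequently $W_0\cap[\lambda]^{\aleph_2}$ is cofinal in $[\lambda]^{\aleph_2}$.
\end{lemma}

\begin{proof}
If $\lambda^{\aleph_2}=\lambda$, then $[\lambda]^{\le\aleph_2}\sse W_0$. For $\lambda<\aleph_\om$ we show by induction on $j\ge k$ that $A\cap\om_j\in W_0$, starting from $A\cap\om_k=\om_k$. The ordinal $\gamma=\sup(A\cap\om_{j+1})$ has uncountable cofinality, and $A$ includes a club of $\gamma$. So $\alpha\in A\cap\gamma$ iff $\alpha\in\pi_\beta[A\cap\om_j]$ for club many $\beta<\gamma$. This defines $A\cap\om_{j+1}$ from parameters in $W_0$.
\end{proof}

\begin{definition}
A \emph{model} is a member of one of the following families.
\begin{itemize}
\item $\cs_0$ consists of the countable elementary sets in $W_0$.
\item $\cs_1$ consists of the elementary $N\in W_0$ such that $|N|=\aleph_1$, $\om_1\sse N$ and $\pi_N[\delta]\in\sk(N)$ for club many $\delta<\om_1$.
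\item $\cs_2$ consists of the sets $A\cap\lambda$ for approachable $A$ of size $\aleph_2$.
\end{itemize}
Let $\cy=\{\pi_\alpha[\delta]:\om_1\le\alpha<\om_2,\ \delta<\om_1\}$. A \emph{time} is an $\emptyset$-closed set which is either a member of $\cy$, or an ordinal $\xi\in(\om_1,\om_2)$ such that $\pi_\xi[\delta]\in\sk(\xi)$ for club many $\delta<\om_1$.
\end{definition}

From now on $y,y'$ denote countable times, and $\delta_y=y\cap\om_1$. Uncountable times have cofinality $\om_1$. Since $\cy$ is definable and has size $\aleph_2$, all times belong to $W_0\cap\sk(\om_2)$. Comparing filtrations and using \eqref{code}, we see that if $A$ is approachable of size $\aleph_1$, then $A\cap\lambda\in\cs_1$ and $A\cap\om_2$ is a time. Likewise, for club many $\zeta<\om_1$ we have that $A^\zeta\cap\lambda\in\cs_0$ and $A^\zeta\cap\om_2$ is a time.

For an uncountable model $Z$ and $t\sse\om_2$ put $Z_t=\pi_Z[t\cap|Z|]$. If $Z\in A\prec\fh^+$ and $A\cap\om_2=t$, then by \eqref{code}
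\begin{equation}\label{meet}
Z_t=A\cap Z\quad\text{and}\quad W\cap\sk(Z_t)=W\cap A\cap\sk(Z).
\end{equation}
In particular, if $N\in\cs_1$ and $y,y'$ are $\{N\}$-closed with $\delta_y<\delta_{y'}$, then $N_y\in\sk(N_{y'})$.

\begin{lemma}\label{shadow}
If $Z$ is a model and $t$ is a $\{Z\}$-closed time with $|t|<|Z|$, then $Z_t$ is a model and $Z_t\in\sk(Z)$. If $\xi\in y$ is an uncountable time, then $y\cap\xi$ is a time and belongs to $\sk(\xi)$.
\end{lemma}

\begin{proof}
Let $A=\sk(t\cup\{Z\})$. The set $Z_t$ is elementary and lies in $W_0$. If $Z\in\cs_1$, then $A$ contains a club of $\delta<\om_1$ with $\pi_Z[\delta]\in e[Z]$, and $\delta_t$ lies in it. The same argument, with $\pi_\cy[\xi]$ in place of $e[Z]$, proves the last assertion.

Let $Z\in\cs_2$. There is a continuous increasing sequence $(F^\zeta:\zeta<\om_2)$ of sets of size $\aleph_1$ with union $Z$, such that each of the sets $F^\zeta$ and $\bigcup_{\zeta\in z}\pi_{F^\zeta}[z\cap\om_1]$ $(z\in\cy)$ lies in $e[Z]$ provided it lies in $W$. Indeed, take $F^\zeta=A^\zeta\cap\lambda$ for a chain witnessing $Z\in\cs_2$. By elementarity there is such a sequence in $A$. Then $Z_t$ is one of the listed sets, so $Z_t\in\sk(Z)$. Finally, let $t$ be uncountable. Club many countable subsets of $t$ are $\{Z\}$-closed times $y\in\sk(t)$, and for these $Z_y\in\sk(Z_t)$ by \eqref{meet}. Hence $Z_t\in\cs_1$.
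\end{proof}

The \emph{height} of $X\sse\lambda$ is $\hgt X=\sup(X\cap\om_3)$. A \emph{tower} is a nonempty countable set $T\in W$ of infinite subsets of $\lambda$ of size at most $\aleph_2$ with distinct heights. Its height is $\sup\{\hgt Z+1:Z\in T\}$. A \emph{node} is a model or a tower. For nodes and for times, $Z<X$ means $\hgt Z<\hgt X$.

Put $\bar X=X$ for a model and $\bar X=\{X\}$ for a tower, and write
\[
\hull X=\sk(\bar X),\qquad \hull{t,X}=\sk(t\cup\bar X).
\]
We call $t$ \emph{legal for} $X$ if it is $\bar X$-closed. No time is legal for a member of $\cs_2$, and no countable time is legal for a member of $\cs_1$.

Write $Z\lhd X$ if $X$ is a model and $Z\in\hull X$, or $X$ is a tower and $Z\in X$. A \emph{chain} is a finite set of nodes $X^0\lhd\dots\lhd X^k$, possibly empty, whose first node is a model. Heights increase along a chain. We denote by $X^-$ the predecessor of $X$ in the chain, with $X^-=\emptyset$ for the first node. The \emph{cell} of $X$ consists of all nodes $Z$ with $X^-<Z<X$.

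If $Z<X$ are in a chain, then $Z\in\hull{\om_2,X}$. It follows that for $M\in\cs_2$ and $Z$ in the same chain, $Z\in\hull M$ iff $Z<M$, and $M\in\hull{\om_2,Z}$ iff $M<Z$. Note also that $\sup(\hull{\om_2,X}\cap\om_3)=\hgt X$ for every model $X$.

Suppose that $A\prec\fh^+$ and that $t=A\cap\om_2$ is a time. We say that $A$ \emph{cuts} a node $Z$ if $Z\in A$ and $Z\not\sse A$. Then $Z$ is a model, $|t|<|Z|$ and $Z_t\lhd Z$. The nodes with heights in $[\hgt Z_t,\hgt Z)$ form a \emph{gap} of $A$. By elementarity $A$ contains no ordinal from this interval, and so no node from the gap.

\begin{lemma}\label{walk}
Let $A$ and $t$ be as above. Let $s$ be a chain, let $B<X$ be in $s\cup\{\emptyset\}$, and let $\bar X\sse A$. Suppose that $Z_t\in s$ whenever $A$ cuts $Z\in s$ and $B<Z<X$. Then each $Y\in s$ with $B<Y\le X$ satisfies one of the following.
\begin{enumerate}
\item $\bar Y\sse A$, so that $Y^-\in A$. Moreover $Y=X$, or $Y\in A$, or $Y=Z_t$ for some $Z\in s$ cut by $A$.
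\item $Z_t<Y\le Z$ for some $Z\in s$ cut by $A$, so that neither $Y^-$ nor any node in the cell of $Y$ belongs to $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use downward induction. If $Y$ satisfies (1), then $Y^-$ satisfies (2) or (1) according as it is cut by $A$ or not. If $Y$ satisfies (2), then $Y^-$ satisfies (2) or equals $Z_t$.
\end{proof}

\begin{definition}
A \emph{clock} is a finite set $c=\{t^0,\dots,t^k\}$ of times such that $t^i\in\sk(t^{i+1})$, and $y\cap\xi\in c$ whenever $y,\xi\in c$ and $\xi\in y$. A time is \emph{compatible} with $c$ if it belongs to some clock including $c$.
\end{definition}

The following properties are essentially from \cite{neeman}.

\begin{lemma}\label{clock}
Let $c$ be a clock.
\begin{enumerate}
\item If $t'<t$ are in $c$, then either $t'\in\sk(t)$, or $t$ is countable and $t\cap\xi\le t'<\xi$ for some uncountable $\xi\in c\cap t$.
\item $c$ is closed under intersections. Let $y,t\in c$. If $t$ is uncountable or $\delta_y\le\delta_t$, then $y\cap t$ is an initial segment of $y$. Moreover, $y\cap t\in\sk(t)$ iff $t$ is uncountable or $\delta_y<\delta_t$.
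\item If $y,y'\in c$, $\xi\in y'$ and $y\cap y'\sse\xi<\sup y$, then $\min(y\setminus\xi)\in c$.
\item If $u\in c$, then $c\cap\sk(u)$ is a clock. If $d\in\sk(u)$ is a clock including it, then some clock includes $c\cup d$.
\end{enumerate}
\end{lemma}

\begin{proof}
The induction of Lemma \ref{walk}, applied to $A=\sk(t)$, shows the following for $t'\le t$ in $c$. Either $t'\sse t$ and the predecessor of $t'$ is in $\sk(t)$, or $t\cap\xi<t'\le\xi$ for some uncountable $\xi\in c\cap t$. This gives (1). It also shows that $t'\sse t$ whenever $t$ has an element strictly between $\sup t'$ and the supremum of the predecessor of $t'$.

(2) The assertion on initial segments holds because $y\cap\alpha=\pi_\alpha[\delta_y\cap|\alpha|]$ for $\alpha\in y$. For uncountable $t$ the rest follows from (1). For two countable times use induction on their positions. By (1), either the lower one belongs to the hull of the higher one, or the higher one can be replaced by a proper initial segment from $c$ without changing the intersection. Finally, if $t$ is countable and $y\cap t\in\sk(t)$, then $\delta_{y\cap t}<\delta_t$.

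(3) Since $\xi\notin y$, the ordinal $\xi^*=\min(y\setminus\xi)$ has uncountable cofinality. Let $t\in c$ be least with $\sup t\ge\xi^*$. If equality holds, then $t=\xi^*$. Otherwise $t\sse y$. The supremum of the predecessor of $t$ then lies in $y\cap\xi^*\sse\xi$, so $t\sse y'$ as well. This contradicts $y\cap y'\sse\xi$.

(4) The first assertion follows from the first paragraph. Add to $c\cup d$ all the sets $y\cap\xi$ with $y\in c$, $\xi\in d\setminus c$ and $\xi\in y$. If $y\cap u\in\sk(u)$, then $y\cap\xi=(y\cap u)\cap\xi$ is already in $d$. Otherwise $u$ is countable and $y\cap\xi=\pi_\xi[\delta_y]$ with $\delta_y\ge\delta_u$. For fixed $\xi$ the latter sets form a sequence leading from $u\cap\xi$ to $\xi$, each term lying in the hull of the next. Thus the resulting set arises from $d$ by filling each nonempty interval $[u\cap\xi,\xi)$, $\xi\in d$, with such a sequence or with the corresponding part of $c$, and then appending the part of $c$ from $u$ on. The predecessor of $\xi$ in $d$ lies in $\sk(u)\cap\sk(\xi)=\sk(u\cap\xi)$. The required intersections are present, since any of these times which is an element of some $y\in d$ belongs to $d$.
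\end{proof}

\section{Hidden models}

\begin{lemma}\label{ladder}
For $M\in\cs_2$ and $i<\om_1$ there is a club $E$ such that:
\begin{enumerate}
\item if $\zeta\in E$, then $\zeta$ lies in every club from $e_i[M_\zeta]$;
\item if $b\in e_i[M]$ is a countable subset of $E$, then $\{M_\zeta:\zeta\in b\}\in e_i[M]$;
\item if $\eta<\zeta\in E$, then $\hgt M_\eta<\hgt M_\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A=\bigcup_{\zeta<\om_2}A^\zeta$ witness $M\in\cs_2$. Let $E$ consist of the limit points of the club $\{\zeta:A^\zeta\cap\om_2=\zeta,\ A^\zeta\cap\lambda=M_\zeta\}$. Then (3) is clear, and (1) holds because $e_i[M_\zeta]\sse A^\zeta$. The set in (2) lies in $W_i$ because $M$ and $b$ do. It lies in $A$ because it equals $\{A^\zeta\cap\lambda:\zeta\in b\}$.
\end{proof}

Let $E^i_M$ be the $<_\theta$-least such club and put $E_M=\bigcap_{i<\om_1}E^i_M$. Each $E^i_M$ is definable in $\fh$ from $M$ and $W_i$, so it belongs to $W$. The club $E_M$ need not belong to $W$, but it belongs to $\sk(\{M\})$. Hence it contains every $\{M\}$-closed ordinal below $\om_2$. By \eqref{code} and Lemma \ref{ladder}(2), for countable $b\sse E_M$,
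\begin{equation}\label{piece}
b\in W\cap\hull M\quad\text{implies}\quad\{M_\zeta:\zeta\in b\}\in W\cap\hull M.
\end{equation}
Put $o(M,\zeta)=\otp(M_\zeta\cap\om_3)$.

\begin{definition}
Let $\xi\in y$ be an uncountable time. A model $M\in\cs_2$ is \emph{$(\xi,y)$-hidden} if $\xi$ is $\{M\}$-closed, the set $b=(E_M\cap y)\setminus\xi$ belongs to $W\cap\hull M$, and $o(M,\zeta)\notin y$ for all $\zeta\in b$.
\end{definition}

Such an $M$ is also $(\xi,y')$-hidden whenever $\xi\in y'\sse y$. For an uncountable time $\xi$ legal for a node $X$, and for $B$ a node or $\emptyset$, put
\[
\cm(B,X,\xi)=\{M\in\cs_2: B\in\hull M\text{ and }M\in\hull{\xi,X}\}.
\]

\begin{lemma}\label{hidden}
Let $N\in\cs_1$, let $y$ be $\{N\}$-closed, and let $\xi\in y$ be a time legal for $N$. Then every $M\in\cm(N_y,N,\xi)$ is $(\xi,y)$-hidden.
\end{lemma}

\begin{proof}
Clearly $\xi$ is $\{M\}$-closed. Put $A=\sk(y\cup\{N\})$, and let $C$ be the intersection of the countably many clubs in
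\[\textstyle
e[N_y]=\bigcup_{i<\delta_y}e_i[N_y].
\]
Then $C\in W$, since $N_y$ and $(W_i:i<\delta_y)$ are in $W$. Also $C$ is definable in $\fh^+$ from $N_y$, which lies in $\hull M\cap\hull N$. By \eqref{meet} and \eqref{code}, $C\in e_i[M_\xi]$ for some $i$. So $E_M\setminus\xi\sse C$ by Lemma \ref{ladder}(1).

\begin{claim}\label{allclubs}
Each $\zeta\in(C\cap y)\setminus\xi$ lies in every club $D\in W\cap\hull{\xi,N}$.
\end{claim}

\begin{proof}
First, $\zeta$ lies in every club from $e[N]$. Otherwise, as $\zeta,N\in A$, there would be a counterexample in $A\cap e[N]=e[N_y]$.

Now write $D=e_i(\beta)$ with $\beta\in\hull{\xi,N}\cap\lambda$. The ordinal $\beta$ belongs to a subset of $\lambda$ of size at most $\aleph_2$ which is an element of $\hull N$. By Lemma \ref{trace} and elementarity, $\beta\in Y$ for some $Y\in W_0\cap[\lambda]^{\aleph_2}\cap\hull N$. The diagonal intersection of the clubs among the sets $e_i(\pi_Y(\alpha))$, $\alpha<\om_2$, belongs to $W\cap\hull N=e[N]$, so it contains $\zeta$. The index $\pi_Y^{-1}(\beta)$ of $D$ lies in $\hull{\xi,N}\cap\om_2=\xi\sse\zeta$. Hence $\zeta\in D$.
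\end{proof}

The claim applies to every $E^i_M$. Therefore
\[
(E_M\cap y)\setminus\xi=(C\cap y)\setminus\xi\in W\cap\hull M.
\]
Fix $\zeta$ in this set and let $\gamma=M\cap\om_3$. Since $\hgt N_y<\gamma<\hgt N$, we have $\gamma\notin A$. For $\beta\in N\cap[\om_2,\om_3)$, consider the set of $\eta<\om_2$ such that $\pi_\beta[\eta]\cap\gamma=M_\eta\cap\beta$ and, in case $\gamma<\beta$, also $\gamma\in\pi_\beta[\eta]$. It is a club in $W\cap\hull{\xi,N}$, so it contains $\zeta$. It follows that $\gamma$ is the $o(M,\zeta)$-th element of
\[\textstyle
\bigcup\{\pi_\beta[\zeta]:\beta\in N\cap[\om_2,\om_3)\}.
\]
This set belongs to $A$ and $\gamma$ does not. So $o(M,\zeta)\notin y$.
\end{proof}

\section{The forcing}

A \emph{condition} of $\cp$ is a pair $p=(c_p,s_p)$ consisting of a clock and a chain. Thus $\cp\sse W$. To define the ordering we need some terminology.

For a tower $T$ and $N\in T$ let $T\rest N=\{Z\in T:\hgt Z<\hgt N\}$. We call $N$ an \emph{entry} of $T$ if $N\in\cs_1$ and $T\rest N\in\hull N$. An entry $N$ of $T\in s_p$ is \emph{live} in $p$ if $T^-<N$, and in that case $T^-\in\hull N$. A node is \emph{available} in $p$ if it belongs to $s_p$ or is a live entry.

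Consider triples $(B,X,\xi)$ in which $\xi$ is an uncountable time legal for $X$.
\begin{itemize}
\item The triple is a \emph{slot} of $p$ if either $X\in s_p$ and $B=X^-$, or $X$ is a live entry of some $T\in s_p$, $B=T^-$ and $\xi=X\cap\om_2$.
\item It is \emph{reserved} by a clock $c$ if either $\xi\in c$, or there is $y\in c$ such that $\xi\in y$ and all members of $\cm(B,X,\xi)$ are $(\xi,y)$-hidden.
\item A condition $q$ is \emph{ready} for it if either $\xi$ is incompatible with $c_q$, or $M_\xi$ is available in $q$ for every $M\in s_q\cap\cm(B,X,\xi)$.
\end{itemize}

\begin{definition}\label{order}
We let $q\le p$ if the following hold.
\begin{enumerate}
\item[(O1)] $c_p\sse c_q$, $s_p\sse s_q$, and every node available in $p$ is available in $q$.
\item[(O2)] Suppose that $t\in c_p$ is legal for $X\in s_p$, and that $Z\in s_q$ lies in the cell of $X$ in $p$ and is cut by $\hull{t,X}$. Then $Z_t\in s_q$. If moreover $Z\in\cs_1$, then $q$ is ready for $(Z_t,Z,\xi)$ for every time $\xi\in t$ legal for $Z$.
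\item[(O3)] $q$ is ready for every slot of $p$ reserved by $c_p$.
\end{enumerate}
\end{definition}

In all these uses of readiness, the members of $s_q\cap\cm(B,X,\xi)$ lie strictly between $B$ and $X$. So (O2) and (O3) concern only those cells of $p$ to which $q$ adds nodes. In particular $p\le p$.

\begin{lemma}\label{persist}
Let $q'\le q$ and $B\in s_q\cup\{\emptyset\}$. Suppose that $X\in s_q$, or that $X$ is a live entry in $q$ with $X\cap\om_2=\xi$. If $(B,X,\xi)$ is reserved by $c_q$ and $q$ is ready for it, then so is $q'$.
\end{lemma}

\begin{proof}
Assume that $\xi$ is compatible with $c_{q'}$ and let $M\in s_{q'}\cap\cm(B,X,\xi)$. By (O1) we may assume that $M\notin s_q$. Put $A=\hull{\xi,X}$. Among the slots $(B',X',\xi)$ of $q$ with $M\in\hull{\xi,X'}\sse A$ choose one with $X'$ of least height. There is such a slot, since we can take $X'=X$.

Suppose that $M<B'$. Then $M\in\hull{\om_2,B'}$, and $B'\in A$. If $A$ does not cut $B'$, then $M\in\hull{\xi,B'}\sse A$ by Lemma \ref{closed}(1), contrary to minimality. If $A$ cuts $B'$, then $B'\in\cm(B,X,\xi)$. So $B'_\xi$ is available in $q$, and $M\in\hull{B'_\xi}\sse A$ by \eqref{meet}. This again contradicts minimality.

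Hence $B'<M<X'$. No node of $s_q$ lies between $B'$ and $X'$, so $B\le B'$ and
\[
M\in\cm(B',X',\xi)\sse\cm(B,X,\xi).
\]
Thus the slot $(B',X',\xi)$ is reserved by $c_q$, and (O3) applies.
\end{proof}

\begin{lemma}
The relation $\le$ is transitive.
\end{lemma}

\begin{proof}
Let $q'\le q\le p$. For $q'$ and $p$, (O1) is clear and (O3) follows from Lemma \ref{persist}. Let $t,X$ and $Z\in s_{q'}$ be as in (O2). If $Z\in s_q$, then $Z_t\in s_q$. The triples $(Z_t,Z,\xi)$ in question are reserved by $c_q$ according to Lemma \ref{hidden}, so Lemma \ref{persist} applies to them. If $Z\notin s_q$, then by Lemma \ref{walk} it lies in the cell of some $Y\in s_q$ with $\bar Y\sse\hull{t,X}$. Then $t$ is legal for $Y$, and $Z\in\hull{t,Y}$ by Lemma \ref{closed}(1). Now use (O2) for $q'\le q$.
\end{proof}

\begin{lemma}\label{insert}
Let $N$ be a live entry of $T\in s_q$. There is $q'\le q$ with $c_{q'}=c_q$ and $N\in s_{q'}$ such that all nodes of $s_{q'}\setminus s_q$ lie in the cell of $T$ and none of them is in $\cs_2$.
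\end{lemma}

\begin{proof}
Between $T^-$ and $T$ insert first $T\rest N$, then the models $N_y$ for the countable $y\in c_q$ legal for $T$, and then $N$. This is a chain, because $T^-\in T\rest N$ and $T\rest N\in W\cap\hull{y,T}\cap\hull N\sse\hull{N_y}$. The other live entries of $T$ become live entries of $T\rest N$ or remain live in $T$. The only uncountable node added is $N$, so (O2) holds by construction. All demands of readiness are vacuous.
\end{proof}

For a node $X$ let $L(X)$ be the set of ordinals below $\om_2$ which are legal for $X$. For a tower $T$ let $L'(T)$ be the set of ordinals $N\cap\om_2$, where $N$ is an entry of $T$. Call $q$ \emph{saturated} if the following holds for every $y\in c_q$ and every set $L$ of the form $L(X)$ or $L'(X)$ with $X\in s_q$: if $L\cap y$ has a largest element and this element is a time compatible with $c_q$, then it belongs to $c_q$.

\begin{lemma}\label{saturated}
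The saturated conditions are dense in $\cp$.
\end{lemma}

\begin{proof}
We enlarge the clock and keep the chain. If $c\sse d$ are clocks and $y\in c$, then $c\cup\{t\in d:t<y\}$ is a clock. So the finitely many requirements for a given $y$ can be met by adding times below $y$, and they remain met when the clock grows. Do this for the highest countable time, then for the next countable time of the enlarged clock, and so on. The heights decrease, so the process stops.
\end{proof}

\section{Properness}

Following Mitchell \cite{mitchell}, a condition is \emph{strongly $(\bq,\cp)$-generic} if every dense subset of $\cp\cap\bq$ is predense below it. The poset $\cp$ is \emph{strongly proper for} $\bq$ if each $p\in\cp\cap\bq$ has such an extension.

Let $\chi$ be a regular cardinal much larger than $\theta$. Call $\bq\prec H_\chi$ \emph{suitable} if $\fh^+\in\bq$, the set $Q=\bq\cap\lambda$ is a model of size $|\bq|$, and $u=\bq\cap\om_2$ is a time or equals $\om_2$. Approachable submodels of $H_\chi$ and their filtrations show that there are stationarily many suitable $\bq$ of each of the sizes $\aleph_0,\aleph_1,\aleph_2$. All the notions introduced so far are definable in $H_\chi$ from $\fh^+$. Also $\bq\cap W=\hull Q\cap W$, and a time lies in $\bq$ iff it lies in $\sk(u)$.

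\begin{theorem}\label{proper}
$\cp$ is strongly proper for every suitable $\bq$.
\end{theorem}

\begin{proof}
Let $p\in\cp\cap\bq$. For a condition $q$ write $q|Q=(c_q\cap\bq,s_q\cap\bq)$. We shall find $p^Q\le p$ such that for every saturated $q\le p^Q$, the pair $q|Q$ is a condition and every $r\le q|Q$ in $\bq$ is compatible with $q$. By Lemma \ref{saturated} this suffices.

If $Q\in\cs_2$, let $p^Q=(c_p,s_p\cup\{Q\})$. For $q\le p^Q$ we have $c_q\sse\bq$, and $s_q\cap\bq$ is the part of $s_q$ below $Q$. Given $r\le q|Q$ in $\bq$, the pair $(c_r,s_r\cup s_q)$ is a condition. It extends $r$ because it adds nothing to the cells of $r$. It extends $q$ because $r\le q|Q$, no time is legal for $Q$, and the cells above $Q$ are unchanged.

Assume from now on that $u$ is a time. Let the clock of $p^Q$ include $c_p\cup\{u\}$, which is possible by Lemma \ref{clock}(4). Let its chain be
\[
s_p\cup\{Z_u:Z\in s_p\text{ is cut by }\hull Q\}\cup\{Q\}.
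\]
This is a chain by \eqref{meet}. If $Z_u$ has been added and some time is legal for $Z$, then $Z_u$ is countable. Hence $p^Q\le p$.

\begin{claim}\label{master}
Let $q\le p^Q$ and let $Z\in s_q$ be cut by $\hull Q$. Then $Z_u\in s_q$. If $Z\in\cs_1$, then $q$ is ready for $(Z_u,Z,\xi)$ for every time $\xi\in u$ legal for $Z$.
\end{claim}

\begin{proof}
If $Z\in s_p$, these triples are slots of $p^Q$, reserved by Lemma \ref{hidden}, and (O3) applies. Otherwise $Z$ lies in the cell of a node $Y$ of $p^Q$ with $\bar Y\sse\hull Q$. Then $Z\in\hull{u,Y}$, and (O2) applies.
\end{proof}

Fix a saturated $q\le p^Q$. By Claim \ref{master} and Lemmas \ref{walk} and \ref{clock}(4), $q|Q$ is a condition. Fix $r\le q|Q$ in $\bq$, and call the nodes of $s_r\setminus s_q$ \emph{new}. We first construct $q^*\le q$ containing the new nodes, and then extend it to a condition below $r$.

By Lemma \ref{walk}, each new node $Z$ lies in the cell of some $H\in s_q$ with $\bar H\sse\hull Q$. We call $H$ the \emph{host} of $Z$ and write $B$ for its predecessor in $q$. Either $H=Q$, or $H$ is $X$ or $X_u$, where $X$ is the successor of $B$ in $q|Q$. The letters $B,H,X$ keep this meaning through Claim \ref{belowq}. The last new node in the cell is $\lhd H$, so $Z\in\hull{\om_2,H}$, and therefore $Z\in\hull{u,H}$. By Lemma \ref{closed}(1), for $t,t'$ legal for $H$ we have
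\begin{equation}\label{inter}
\hull{t,H}\cap\hull{t',H}=\hull{t\cap t',H}.
\end{equation}

\begin{claim}\label{transfer}
If a time $t\in\bq$ is legal for $H$, then $H\ne Q$ and $t$ is legal for $X$. If moreover $t$ is uncountable, $y\in\bq$ and all members of $\cm(B,H,t)$ are $(t,y)$-hidden, then so are all members of $\cm(B,X,t)$.
\end{claim}

\begin{proof}
By elementarity $\bq\cap\hull{t,X}\sse\hull{t,H}$, and a counterexample to either assertion about $X$ could be found in $\bq$. If $H=Q$, the same argument would show that $t$ is $\lambda$-closed, which is absurd.
\end{proof}

For a new $M\in\cs_2$ with host $H$ put
\[
c(M)=\{t\in c_q:t\text{ is legal for }H\text{ and }M\in\hull{t,H}\}.
\]
This set contains $u$, consists of $\{M\}$-closed times, and is closed under intersections by \eqref{inter}. It is a clock. Indeed, suppose that $t'<t$ are consecutive in $c(M)$ and $t'\notin\sk(t)$. Then the time $\xi=\min(t\setminus\sup t')$ given by Lemma \ref{clock}(1) is legal for $H$ by Lemma \ref{closed}, so it is a member of $c(M)$ between them.

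For $t\in c(M)$ we have $B\in\hull{M_t}$, so $M_t$ lies in the cell of $H$. By Claim \ref{transfer} and (O2) for $r\le q|Q$,
\begin{equation}\label{visible}
M_t\text{ is a new node for every }t\in c(M)\cap\bq.
\end{equation}

A pair $(\xi,y)$ is a \emph{demand} on $M$ if $y\in c_q$, $M$ is $(\xi,y)$-hidden, $\xi$ is compatible with $c_q$, $M\in\hull{\xi,H}$, and at least one of $\xi,y$ is legal for $H$.

\begin{claim}\label{dichotomy}
Let $(\xi,y)$ be a demand on $M$, let $t\in c(M)$ and let $\xi<\sup t$. Then either $\xi\in y\cap t\in\sk(t)$, or $t$ is countable and $\min(t\setminus\xi)\in c(M)$.
\end{claim}

\begin{proof}
If $t$ is uncountable, the first alternative holds. So let $t$ be countable and put $\xi^*=\min(t\setminus\xi)$. Note that $M\in\hull{\xi^*,H}$.

If $y\cap t\sse\xi$, then $\xi^*\in c_q$ by Lemma \ref{clock}(3), and $\xi^*$ is legal for $H$ by Lemma \ref{closed}(3). So $\xi^*\in c(M)$. If $y\cap t\not\sse\xi$ and $\delta_y<\delta_t$, the first alternative holds by Lemma \ref{clock}(2).

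In the remaining case $y\cap t$ is an initial segment of $t$ containing $\xi^*$. By Lemma \ref{closed}(3), $\xi^*$ is $\{M\}$-closed, so $\xi^*\in E_M$. Since $M$ is $(\xi,y)$-hidden, $o(M,\xi^*)\in t\setminus y$. Thus $o(M,\xi^*)\ge\sup(y\cap t)$, and no ordinal in $(\xi^*,\sup(y\cap t)]$ is legal for $H$. By Lemma \ref{closed}(2), $y\cap t$ is not legal for $H$, and hence neither is $y$. So $\xi$ is legal for $H$, and then so is $\xi^*$. This shows that $\xi^*$ is the largest element of $L(H)\cap y\cap t$. By Lemma \ref{clock}(1), every clock containing $t$ and $\xi$ contains $\xi^*$. Since $q$ is saturated, $\xi^*\in c_q$, and so $\xi^*\in c(M)$.
\end{proof}

For $t\in c(M)$ let $t^+$ be its successor in $c(M)\cup\{\om_2\}$. Note that $M_{\om_2}=M$. Let $b$ be the union of the sets $(E_M\cap y)\setminus\xi$, taken over all $y\in c_q\cap\sk(t^+)$ and $\xi>\sup t$ such that $M$ is $(\xi,y)$-hidden. For each $y$ only the least such $\xi$ matters, so this is a finite union. Put
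\[
T(M,t)=\{M_t\}\cup\{M_\zeta:\zeta\in b\}.
\]

\begin{claim}\label{tower}
$T=T(M,t)$ is a tower and $M_t\lhd T\lhd M_{t^+}$. If $(\xi,y)$ is a demand on $M$ and $\sup t<\xi<\sup t^+$, then $M_\xi$ is an entry of $T$.
\end{claim}

\begin{proof}
We have $b\in W\cap\hull M$, so $T\in W\cap\hull M$ by \eqref{piece}. The heights in $T$ are distinct by Lemma \ref{ladder}(3). Also $T\in\sk(t^+\cup\{M\})$, so $T\in\hull{M_{t^+}}$ by \eqref{meet}.

Let $(\xi,y)$ be as stated. Then $\xi\in y\cap t^+\in c_q\cap\sk(t^+)$. This is trivial if $t^+=\om_2$. Otherwise it follows from Claim \ref{dichotomy}, since no member of $c(M)$ lies between $t$ and $t^+$. As $M$ is $(\xi,y\cap t^+)$-hidden, $\xi\in b$. By Lemma \ref{shadow}, $M_\xi\in\cs_1$. Since $\xi$ is compatible with $c_q$, the hull $\sk(\xi)$ contains $t$ and all the sets $y'\cap\xi$ with $y'\in c_q$. So $b\cap\xi$ and $T\rest M_\xi$ belong to $\sk(\xi\cup\{M\})$. The latter set also belongs to $W\cap\hull M$, and hence to $\hull{M_\xi}$.
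\end{proof}

We now define $q^*$. Its clock is any clock including $c_q\cup c_r$, as provided by Lemma \ref{clock}(4). Its chain $s^*$ is obtained from $s_r$ by appending the part of $s_q$ from $Q$ on, and by filling the gap between $Z_u$ and $Z$, for each $Z\in s_r$ cut by $\hull Q$, as follows.
\begin{enumerate}
\item[(a)] If $Z\in s_q$, use the nodes of $s_q$ in this gap.
\item[(b)] If $Z=M_\xi$ for a new $M\in\cs_2$ and an uncountable $\xi\in c(M)\cup\{\om_2\}$, use the nodes $M_t$ and $T(M,t)$ for all $t\in c(M)$ with $u\cap\xi\le t<\xi$.
\item[(c)] Otherwise $Z\in\cs_1$ is new and $u$ is countable. Use the nodes $Z_y$ for all $\{Z\}$-closed $y\in c_q$ with $\delta_y\ge\delta_u$.
\end{enumerate}
In (b) the model $M$ is unique. It has the same host $H$ as $Z$, and it is the only element of $\hull{\xi,H}$ whose intersection with $\hull{\xi,H}$ is $Z$. In each case we insert a $\lhd$-increasing sequence leading from $Z_u$ to $Z$, and the predecessor of $Z$ in $r$ lies in $\hull{Z_u}$ by \eqref{meet}. So $s^*$ is a chain including $s_q\cup s_r$.

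The towers of $r$ keep their predecessors, so every node available in $r$ is available in $q^*$. Each uncountable node added in (b) or (c) has the form $M_\zeta$ with $\zeta\in c(M)\setminus\bq$. By \eqref{visible} and Lemma \ref{clock}(1) applied to $c(M)$, every $t\in c(M)\setminus\bq$ is used in (b). Hence, for each new $M\in\cs_2$,
\begin{equation}\label{all}
M_t\in s^*\text{ for every }t\in c(M).
\end{equation}

\begin{claim}\label{met}
If $(\xi,y)$ is a demand on $M$, then either $M_\xi$ is available in $q^*$, or $\xi\in y\cap u\in\bq$.
\end{claim}

\begin{proof}
Suppose that the second alternative fails. By \eqref{all} we may assume that $\xi\notin c(M)$. By Claim \ref{dichotomy} applied to $u$, either $\xi>\sup u$, or $u\cap\xi^*<\xi<\xi^*$ for some $\xi^*\in c(M)\cap u$. In both cases there is a last $t\in c(M)$ below $\xi$, and $t\notin\bq$. So $T(M,t)$ belongs to $s^*$ and has predecessor $M_t$. By Claim \ref{tower}, $M_\xi$ is a live entry of it.
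\end{proof}

\begin{claim}\label{belowq}
$q^*\le q$.
\end{claim}

\begin{proof}
Only the cells of hosts have received nodes, so fix a host $H$. If $H$ is a tower, then it belongs to $q|Q$, and its live entries are available in $r$. This gives (O1). When checking readiness we assume that $\xi$ is compatible with $c_{q^*}$, and hence with $c_q$ and $c_r$.

\smallskip
\emph{First part of} (O2). Let $t\in c_q$ be legal for $H$, and let $Z\in s^*$ lie in the cell of $H$ and be cut by $A=\hull{t,H}$. If $Z\in\cs_2$, then $Z$ is new, $t\in c(Z)$, and \eqref{all} applies. So let $Z=N\in\cs_1$ and $t=y$, and put $y'=y\cap u$. We record one observation, which follows from \eqref{inter}, Claim \ref{transfer} and Lemma \ref{clock}(2).
\begin{itemize}
\item[$(*)$] If $N$ is new and $y'\in\bq$, then $y'$ is an initial segment of $y$, $N\in\hull{y',H}$ and $N_y=N_{y'}$, and (O2) for $r\le q|Q$ applies to $y'$, $X$ and $N$.
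\end{itemize}

Suppose that $N=M_\zeta$ for a new $M\in\cs_2$ and some $\zeta\in c(M)$. Then $\zeta=N\cap\om_2\in A$. Write $M=f(\bar\alpha,\bar x)$, where $f$ is a Skolem function, $\bar\alpha$ is a tuple from $\zeta$ and $\bar x$ is a tuple from $\bar H$. By elementarity, $A$ contains a tuple $\bar\beta$ from $\zeta$ such that $M'=f(\bar\beta,\bar x)$ has size $\aleph_2$ and $\pi_{M'}[\zeta]=N$. Both $M$ and $M'$ belong to $\hull{\zeta,H}$ and meet it in $N$, so $M=M'\in A$. Hence $y\cap\zeta\in c(M)$, and $N_y=M_{y\cap\zeta}\in s^*$ by \eqref{all}.

If $N$ is not of this form, then it is new. If $y'\in\bq$, then $N_y\in s_r$ by $(*)$. If $y'\notin\bq$, then $u$ is countable and $\delta_y\ge\delta_u$, so $N_y$ was added in (c).

\smallskip
\emph{Second part of} (O2). With $N,y,y'$ as above, let $\xi\in y$ be a time legal for $N$ and let $M\in s^*\cap\cm(N_y,N,\xi)$. Since $B\in A$ is not in a gap of $A$, we have $B<N_y<M<N$. So $M$ is new and has host $H$. It is $(\xi,y)$-hidden by Lemma \ref{hidden}.

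Suppose first that $N$ is new. Then $y'\in\bq$, since otherwise $M$ would lie in the gap of $\hull Q$ below $N$. If $\xi\in y'$, then $M_\xi$ is available in $r$ by $(*)$. If $\xi\notin y'$, then $y'\sse\xi$, so $N\sse\hull{\xi,H}$ by $(*)$. Then $(\xi,y)$ is a demand on $M$, and $M_\xi$ is available by Claim \ref{met}.

Suppose next that $N$ is not new. Then $N=M'_\zeta$ for a new $M'$ and some $\zeta\in c(M')\setminus\bq$. Here $\zeta\in y\setminus u$ and $\zeta\le\xi$, and $N\sse\hull{\zeta,H}$. So again $(\xi,y)$ is a demand on $M$. The second alternative of Claim \ref{met} would make $y'$ an initial segment of $y$ containing $\xi$ but not $\zeta$. Hence $M_\xi$ is available.

\smallskip
\emph{Condition} (O3). Let $(B,H,\xi)$ be a slot reserved by $c_q$ and let $M\in s^*\cap\cm(B,H,\xi)$. If $\xi\in c_q$, then \eqref{all} applies. Otherwise let $y$ witness that the slot is reserved. Then $(\xi,y)$ is a demand on $M$, and by Claim \ref{met} we may assume that $\xi\in y\cap u\in\bq$. By Claim \ref{transfer}, $(B,X,\xi)$ is a slot of $q|Q$, and $y\cap u$ witnesses that it is reserved by $c_q\cap\bq$. So $M_\xi$ is available in $r$.

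Finally, let $H$ be a tower, let $(B,N,\xi)$ be a reserved slot given by a live entry $N$ of $H$, and let $M\in s^*\cap\cm(B,N,\xi)$. This is also a slot of $q|Q$, and $M,\xi\in\bq$. It suffices to show that it is reserved by $c_q\cap\bq$. This is clear if $\xi\in c_q$, and also if the slot has a witness $y\in c_q$ with $y\cap u\in\bq$. Otherwise take any witness $y$. Then $y\cap u$ is an initial segment of $u$ containing $\xi$, and $o(M,\xi)\in u\setminus y$. If $N'$ is an entry of $H$ with $N'\cap\om_2>\xi$, then $N\in\hull{N'}$, so $N'\cap\om_2>o(M,\xi)$. Hence $\xi$ is the largest element of $L'(H)\cap y\cap u$. Since $q$ is saturated, $\xi\in c_q$.
\end{proof}

It remains to get below $r$. Suppose that $u$ is countable, $N\in s_r\cap\cs_1$, $\xi\in c_r$ is legal for $N$, and $M\in s^*\cap\cm(N_u,N,\xi)$. By Claim \ref{master} applied to $q^*$, the model $M_\xi$ is available in $q^*$. It lies between $N_u$ and $N$, because $N_u\in\hull{M_\xi}$. There are finitely many such models. Using Lemma \ref{insert} repeatedly we obtain $q^{**}\le q^*$ whose chain contains all of them. The nodes added lie in the gaps of $\hull Q$ below members of $s_r$, and none is in $\cs_2$. If $u$ is uncountable, let $q^{**}=q^*$.

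We check that $q^{**}\le r$. The condition $q^{**}$ has nodes in the cell of $Y\in s_r$ only if $Y$ is cut by $\hull Q$. In particular $Y$ is not a tower, which gives (O1). If some time is legal for such a $Y$, then $Y\in\cs_1$, the time is uncountable and $u$ is countable. So (O2) and (O3) concern only models $M\in\cm(Y_u,Y,\xi)$, with $Y\in s_r\cap\cs_1$ and $\xi\in u$ legal for $Y$. Now (O2) holds by the choice of $q^{**}$, and (O3) holds by Claim \ref{master} applied to $q^{**}$. Thus $q^{**}\le q,r$.
\end{proof}

\section{Collapsing $\aleph_4$}

\begin{proof}[Proof of Theorem \ref{main}]
Strong properness is Theorem \ref{proper}. Let $k\le2$, and suppose that $p$ forces $\dot f$ to be a function from $\om_k^V$ to $\om_{k+1}^V$. Take a suitable $\bq$ of size $\aleph_k$ containing $p$ and $\dot f$. Since $\om_k\sse\bq$, the condition $p^Q$ forces the range of $\dot f$ into $\bq$. Hence $\aleph_1$, $\aleph_2$ and $\aleph_3$ are preserved. The cardinals above $\lambda$ are preserved because $\cp\sse W$ and $|W|=\lambda$.

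Let $\mathcal G\sse\cp$ be generic and put $\mathcal C=\cs_2\cap\bigcup_{p\in\mathcal G}s_p$. If $M<M'$ are in $\mathcal C$, then $M\in\hull{M'}$, and distinct members of $\mathcal C$ have distinct heights. These heights are below $\om_3$, so $|\mathcal C|\le\aleph_3$. For each $p$ and each $\alpha<\lambda$ there is a suitable $\bq$ of size $\aleph_2$ containing both, and $p^Q$ forces $\alpha\in\bigcup\mathcal C$. So in $V[\mathcal G]$ the ordinal $\lambda$ is the union of at most $\aleph_3$ sets of size $\aleph_2$. Thus all cardinals in $(\aleph_3,\lambda]$ are collapsed, which also shows that $|\cp|=\lambda$.
\end{proof}

\begin{corollary}
Let $F$ be a nonempty finite set of positive integers which omits at most three positive integers below $\max F$. Then there is a forcing notion which collapses the cardinals $\aleph_n$ for $n\in F$ and no others.
\end{corollary}

\begin{proof}
Collapse these cardinals one at a time in increasing order. When its turn comes, each of them is one of $\aleph_1,\aleph_2,\aleph_3,\aleph_4$ of the current model. Use respectively the L\'evy collapse with finite conditions, \cite{abraham}, \cite{aspero} or Theorem \ref{main} to collapse it and nothing else.
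\end{proof}

\section{Concluding remarks}

The problem for $\aleph_5$ and larger successors of regular cardinals is not settled here, and one can say where the argument stops. Lemma \ref{hidden} needs the countable model $N_y$ to belong to the hull of $M$. In our chains this is automatic, because the hull of a model of the largest size contains every node below it. Once models of size $\aleph_3$ are admitted, a model of size $\aleph_2$ can lie between $N_y$ and $N$ while $N_y$ falls into one of its own gaps. We do not know how to keep room inside such a model in ZFC. We also do not know whether $\cp$ has a matrix version in the sense of \cite{kt} which works without assumptions on cardinal arithmetic.

\end{document}
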